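# Smooth models of ergodic transformations: an obstruction and a construction

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We construct an ergodic transformation of zero entropy which is not a factor of any $C^{1+\alpha}$ map of a compact manifold preserving a smooth measure. Thus the smooth realization problem has a negative answer: infinite entropy is not the only obstruction. In the other direction, every aperiodic ergodic transformation with polylogarithmic growth of entropy is isomorphic to a volume-preserving $C^\infty$ diffeomorphism of the three-torus. This applies to odometers, interval exchanges and horocycle maps.*

## 1. Introduction and main results

### 1.0. Preliminaries

A *system* $(X,\nu,T)$ is an invertible measure-preserving transformation of a standard probability space. We regard a finite partition $P$ as a function with finitely many values. The *$P$-name* of $x$ of length $\ell$ is $(P(x),\dots,P(T^{\ell-1}x))$, and $H_P(\ell)$ is its entropy in bits. The *distance* between two probability laws is the total variation norm of their difference.

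A *smooth system* $(M,\mu,f)$ consists of a compact manifold $M$ of any dimension, a map $f:M\to M$ of class $C^{1+\alpha}$ for some $\alpha\in(0,1]$, and an invariant probability $\mu$ with bounded density with respect to volume. Neither invertibility nor ergodicity is required. Volume-preserving diffeomorphisms are examples, and so are their restrictions to invariant sets of positive volume. A *joining* of $T$ and $f$ is a $T\times f$-invariant probability with marginals $\nu$ and $\mu$.

### 1.1. Historical remarks

Blokh's spectral decomposition [Bl] assigns a model to each kind of limit set of a one-dimensional map. Solenoidal sets are modelled by odometers, and the circle-like sets of graph maps by irrational rotations. Interval exchanges appear when discontinuities are allowed (see [HR]). Basic sets have positive entropy and carry a very large family of invariant measures [Bl, Section 10]. For instance, by Krieger's generator theorem [Kr], every ergodic system of zero entropy occurs as an invariant measure of $x\mapsto4x(1-x)$.

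These measures are singular. Absolutely continuous measures are far more restricted in dimension one [Le], and there are also restrictions in dimension two [P]. This raises the question of which models can describe the volume when the dimension is arbitrary:

*Is every ergodic system of finite entropy isomorphic to a diffeomorphism of a compact manifold preserving a smooth measure?*

This is the *smooth realization problem*, which goes back to von Neumann [vN]; see Katok's account in [Ha, Section 2]. Finite entropy is necessary [Ku], and for homeomorphisms it is sufficient [LT]. Further obstructions were found for $\mathbb Z^k$-actions with $k\ge2$ [KT]. We know of no earlier one for a single transformation in unrestricted dimension; compare [AFLXZ, Section 1].

Positive results come mainly from the method of Anosov and Katok [AK], developed for example in [FK], [FSW] and [FW]. Odometers, generic interval exchanges and the horocycle map of the modular surface are among the open cases listed in [FK]. A smooth system with simple Lebesgue spectrum was recently announced in [O].

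### 1.2. Outline of the approach

Consider orbit segments of a smooth system of length $\ell=2^n$. Noise changes their statistics very little if it is small compared with a certain singular value of the linearized orbit equation. A telescoping sum of Gram determinants shows that, for most $n$, this singular value is not very small. At those scales the map is imitated by a random walk on a rather small graph. We then build a system which, at every scale, obeys a new random rule too long to be stored in such a graph.

For the positive result we use the same mechanism in reverse. At sparse scales a stretch of expansion followed by contraction magnifies a tiny perturbation. The perturbation can then store the rule for the next scale.

Several ingredients have earlier sources:

- Shadowing through a right inverse of the linearized equation is taken from [CP], and the comparison of true and noisy processes is in the spirit of [OW].
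- The example combines random coding with random Cayley graphs [AR] and hierarchical concatenation as in [KT].
- The construction uses successive conjugation [AK], the encoding of digit operations by piecewise affine maps [Mo], Beneš networks [Be], and computation in occupied memory [BCKLS]. Magnification of perturbations is used in [BGH].

### 1.3. Smooth maps and finite graphs

A *source of size at most $V$* is a directed multigraph with at most $V$ vertices, all of the same out-degree $q$, $1\le q\le V$. Each vertex is labelled by a fraction in $[-1,1]$ with denominator at most $V$. The *output* $\tilde y\in[-1,1]^\ell$ is the sequence of labels along a simple random walk started at a uniformly chosen vertex. For large $V$ there are at most $e^{V^3}$ such sources.

Call $\Phi:[-1,1]^\ell\to[0,\infty)$ *tame* if $\Phi(y)\le e^{\|y-y'\|_1}\Phi(y')$ for all $y,y'$.

**Theorem 3.1.** *Let $(M,\mu,f)$ be a smooth system, let $\varphi:M\to[-1,1]$ be Lipschitz, and let $0<\theta<1$. Put $y_n(x)=(\varphi(f^ix))_{0\le i<2^n}$. Let $\mu_n$ be probabilities such that*
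$$\mu_n\le2^n\mu,\qquad \mu_n=\tfrac12\big(\mu_{n+1}+f_*^{2^n}\mu_{n+1}\big).\tag{1.1}$$
*Then there are a constant $C$ and, for large $n$, sets $G_n\subset M$ and sources of size at most $\exp(C2^nn^{-\theta})$ with the following properties:*

*1) $\sum_n\mu_n(M\setminus G_n)/n<\infty$;*

*2) $\int_{G_n}\Phi(y_n)\,d\mu_n\le C2^n\,\mathbb E\,\Phi(\tilde y)$ for every tame $\Phi$, where $\tilde y$ is the output of the $n$-th source.*

### 1.4. A system with no smooth model

**Theorem 4.1.** *For every $\gamma\in(0,1)$ there are an aperiodic ergodic system $(X,\nu,T)$ and a function $\xi:X\to\{-1,1\}$ with the following properties:*

*1) $X$ is generated by partitions $P$ with $H_P(\ell)=O(\ell/(\log\ell)^\gamma)$; in particular $T$ has zero entropy;*

*2) for every joining $\rho$ of $T$ with a smooth system $(M,\mu,f)$ and every $\varphi\in L^2(\mu)$ we have $\int\xi\varphi\,d\rho=0$.*

*Hence $T$ is not isomorphic to a smooth system, and is not a factor of one.*

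The last statement follows by taking the graph joining and $\varphi=\xi$. Products of $T$ with Bernoulli shifts give ergodic systems of every finite entropy with no smooth model.

### 1.5. Systems with a smooth model

Call a partition $P$ *slow* if $H_P(\ell)\le(\log\ell)^C$ for some $C$ and all large $\ell$. Call a system *slow* if slow partitions generate its $\sigma$-algebra.

**Theorem 6.1.** *Every slow aperiodic ergodic system is isomorphic to a $C^\infty$ diffeomorphism of $\mathbb T^3$ with Lebesgue measure.*

**Corollary 6.2.** *The following systems, when ergodic and aperiodic, have such a model: systems with discrete spectrum, interval exchanges, subshifts of polynomial complexity, and time-one maps of horocycle flows on hyperbolic surfaces of finite area.*

In particular, the zero-entropy models named in 1.1 all describe conservative diffeomorphisms of $\mathbb T^3$.

### 1.6. What remains open

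Our theorems leave a gap between the growth rates $(\log\ell)^C$ and $\ell/(\log\ell)^\gamma$. They say nothing about maps which are only $C^1$.

**Problem.** *Does an aperiodic ergodic system have a smooth model whenever it is generated by partitions with $\sum_n2^{-n}H_P(2^n)<\infty$?*

## 2. Technical lemmas

The first two lemmas are used in Section 3, and the other two in Section 6. For a positive definite matrix $\Gamma$, let $e^{-\sigma(\Gamma)}$ be its least eigenvalue.

**Lemma 2.1.** *Let $\Gamma=\begin{pmatrix}\Gamma_1&E\\E^*&\Gamma_2\end{pmatrix}$ be positive definite, and put $\Delta=\log\det\Gamma_1+\log\det\Gamma_2-\log\det\Gamma$. Then $\Delta\ge0$ and*
$$\sigma(\Gamma)\le\max\{\sigma(\Gamma_1),\sigma(\Gamma_2)\}+\Delta+\log2 .$$

**Proof.** Let $1>\kappa_1\ge\kappa_2\ge\dots$ be the singular values of $\Gamma_1^{-1/2}E\,\Gamma_2^{-1/2}$. Then $e^{-\Delta}=\prod(1-\kappa_i^2)\le1$. Moreover $\Gamma\ge(1-\kappa_1)\operatorname{diag}(\Gamma_1,\Gamma_2)$, and $1-\kappa_1\ge\frac12(1-\kappa_1^2)\ge\frac12e^{-\Delta}$. $\square$

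For $\mathbf x=(x_0,\dots,x_\ell)\in(\mathbb R^d)^{\ell+1}$ and $C^1$ maps $f_i$ put
$$\Xi(\mathbf x)=(x_{i+1}-f_i(x_i))_{0\le i<\ell}.$$
For a set $A$ of sequences, let $m_\zeta(A)$ be the Lebesgue measure of the set of initial points $x_0$ of sequences $\mathbf x\in A$ with $\Xi(\mathbf x)=\zeta$.

**Lemma 2.2.** *Let $\Xi$ be defined on the Euclidean ball $B=B(\mathbf p,\varrho)$, with $\Xi(\mathbf p)=0$ and $L=D\Xi(\mathbf p)$. Suppose that $LL^*\ge s^2$ and that $\|D\Xi-L\|\le s/(10d(\ell+1))$ on $B$. Then for $|\zeta|\le s\varrho/8$,*
$$m_0(B)\le4\cdot8^d\,m_\zeta\big(B(\mathbf p,\varrho/2)\big).$$

**Proof.** Let $v(\mathbf x)$ be the orthogonal projection of $\mathbf x-\mathbf p$ to the $d$-dimensional space $\ker L$. Put $L^+=L^*(LL^*)^{-1}$, so that $\|L^+\|\le1/s$.

The derivative of $\Theta=v+L^+\Xi$ is within $1/(10d(\ell+1))$ of the identity. Hence $\Theta$ is injective, its Jacobian lies in $[\frac12,2]$, and $\Theta(B(\mathbf p,\varrho/2))\supset B(0,\varrho/4)$. Thus $(v,\Xi)$ is a coordinate system on $B$ whose Jacobian lies in $[J/2,2J]$ in absolute value, where $J=\sqrt{\det LL^*}$.

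The coordinate system $(x_0,\Xi)$ has Jacobian $1$. So on each level set of $\Xi$ the Jacobian of $x_0\mapsto v$ lies in $[J/2,2J]$. On $B$ we have $|v|\le\varrho$. On the level set $\Xi=\zeta$ in $B(\mathbf p,\varrho/2)$, all values $|v|<\varrho/8$ are attained. Comparing the volumes of these two balls gives the result. $\square$

The next lemma is a marker lemma with control of entropy.

**Lemma 2.3.** *Let $T$ be ergodic, and suppose that the law of the infinite $P$-name has no atoms. For every integer $w\ge2$ there is $\tau:X\to\{0,\dots,w-1\}$ such that $\tau(Tx)\in\{\tau(x)+1,0\}$, each value of $\tau$ has measure at most $2/w$, and*
$$H_\tau(\ell)\le H_P(\ell+4w)+\log_2(2w).$$

**Proof.** Order the infinite forward names $x^+$ lexicographically. Almost surely they are distinct along an orbit. Let $B$ be the set of $x$ with $x^+<(T^ix)^+$ for $0<|i|<w$. Visits to $B$ are at least $w$ apart.

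Suppose $\nu(B)=0$. Take an initial segment $E$ of the order with $0<\nu(E)<1/w$. From almost every point of $E$ we can pass forever to smaller names, by steps shorter than $w$. Then the visits to $E$ have density at least $1/w$ on a half-line, contrary to the ergodic theorem. So $\nu(B)>0$.

Let $\tau$ be the time since the last visit to $B$, modulo $w$. The zeros of $\tau$ have density at most $2/w$, and no other value is more frequent.

The $\tau$-name on $[0,\ell)$ is determined by $\tau(x)$ and by the comparisons of the names starting at times $i<j$ in $(-w,\ell+w)$ with $j-i<w$. Suppose the $P$-name on $[-w,\ell+3w)$ does not decide such a comparison. Then its part on $[\ell+w,\ell+3w)$ has period $j-i$. By the theorem of Fine and Wilf [FiW], the least period $\pi$ of this part divides $j-i$. The comparison is therefore decided at the first later place where $\pi$-periodicity fails, and the outcome does not depend on $i,j$. So one further bit settles all undecided comparisons. $\square$

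**Lemma 2.4.** *Let $\Omega$ be a probability space, and let $Z:X\times\Omega\to\mathcal Z$ take finitely many values. Let $\{X_i\}$ be a finite partition with $\nu(X_i)\le\beta$. Then there are $\omega_i\in\Omega$ such that the function equal to $Z(x,\omega_i)$ on $X_i$ has law within $\sqrt{\beta|\mathcal Z|}$ of the law of $Z$.*

**Proof.** Choose the $\omega_i$ independently. The mass $p_z$ of a value $z$ is a sum of independent variables in $[0,\beta]$, and its mean is the mass of $z$ under $Z$. Its variance is at most $\beta\,\mathbb Ep_z$. So the expected distance is at most $\sum_z\sqrt{\beta\,\mathbb Ep_z}\le\sqrt{\beta|\mathcal Z|}$. $\square$

## 3. Smooth maps and finite graphs

**Proof of Theorem 3.1.** Let $d=\dim M$. Take a fine smooth triangulation of $M$, and let $\partial$ be its $(d-1)$-skeleton. Identify the open $d$-simplices, by charts, with disjoint subsets of $(0,1)^d$. Constants $C$ below depend only on these charts and on $f,\mu,\varphi$.

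In these coordinates $\mu\le C\,dx$, and the $\delta$-neighbourhood of $\partial$ has measure at most $C\delta$. If $x$ and $f(x)$ are $\delta$-far from $\partial$, then $f$ has $C^{1+\alpha}$ norm at most $C$ on the coordinate ball $B(x,\delta/C)$.

**Step A.** *The linearized equation is usually well conditioned.*

For almost every $x$ put $A_i=Df(f^ix)$. For an interval $I$ of integers let $L_I$ be the operator $(v_i)\mapsto(v_{i+1}-A_iv_i)_{i\in I}$, and put $\Gamma_I=L_IL_I^*$.

The matrix $L_I$ has a maximal minor equal to $1$, so $\det\Gamma_I\ge1$. Since $\|\Gamma_I\|\le C$, we get
$$0\le\log\det\Gamma_I\le C|I|,\qquad\sigma(\Gamma_I)\le C|I|.$$

If $I$ is a dyadic interval with halves $I',I''$, the diagonal blocks of $\Gamma_I$ are $\Gamma_{I'}$ and $\Gamma_{I''}$. Let $\Delta_I\ge0$ be the corresponding number from Lemma 2.1. Put
$$a_k=2^{-k}\int\log\det\Gamma_{[0,2^k)}\,d\mu_k,\qquad d_k=2^{-k}\int\Delta_{[0,2^k)}\,d\mu_k .$$
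By (1.1), $d_k=a_{k-1}-a_k$. Since $a_k\ge0$, we obtain $\sum d_k<\infty$.

Put $\ell=2^n$ and $j=\lceil\log_2n\rceil$. Applying Lemma 2.1 through $j$ generations gives
$$\sigma(\Gamma_{[0,\ell)})\le C\ell/n+j\log2+\sum_I\Delta_I ,$$
where the sum is over the dyadic $I\subset[0,\ell)$ longer than $2^{n-j}$. By (1.1) this sum has $\mu_n$-integral $\ell\sum_{n-j<k\le n}d_k$.

Put $s=\exp(-\ell n^{-\theta})$. Let $G_n$ be the set of $x$ such that $\Gamma_{[0,\ell)}\ge s^2$ and $x,\dots,f^\ell x$ are $s$-far from $\partial$. For large $n$, Markov's inequality gives
$$\mu_n(M\setminus G_n)\le n^\theta\sum_{n-j<k\le n}d_k+C\ell^2s .$$
Each $k$ occurs here for $O(\log k)$ values of $n$, all at least $k$. As $\sum d_kk^{\theta-1}\log k<\infty$, statement 1) follows.

**Step B.** *Good orbits are dominated by noisy orbits.*

Put $\varrho=s^{2/\alpha}$, $K=\lceil s^{-2}\varrho^{-1}\rceil$ and $\varepsilon=\ell^2/K$. Among the sequences $(x,\dots,f^\ell x)$ with $x\in G_n$, choose a maximal $\varrho$-separated family $\{\mathbf p\}$. The balls $B(\mathbf p,\varrho)$ cover these sequences, and the balls $B(\mathbf p,\varrho/2)$ are disjoint.

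On $B(\mathbf p,\varrho)$ take $f_i=f$. Then $\|D\Xi-L\|\le C\varrho^\alpha=Cs^2$. So for large $n$, Lemma 2.2 applies to every $\zeta\in[-\varepsilon,\varepsilon]^{d\ell}$. Let $m$ be the average of $m_\zeta$ over this cube, restricted to the union of the smaller balls.

Write $y(\mathbf x)=(\varphi(x_i))_{i<\ell}$. On one ball $y$ varies by at most $C\ell\varrho\le1$ in the norm $\|\cdot\|_1$. Using $\mu_n\le C\ell\,dx$, we obtain for tame $\Phi$
$$\int_{G_n}\Phi(y_n)\,d\mu_n\le C\ell\sum_{\mathbf p}\Phi(y(\mathbf p))\,m_0(B(\mathbf p,\varrho))\le C\ell\int\Phi(y(\mathbf x))\,dm .\tag{3.1}$$

**Step C.** *Noisy orbits are dominated by a source.*

The vertices are the $K^d$ cells of side $1/K$ in $\mathbb R^d/\mathbb Z^d$. Join each cell to the $(2\ell^2+2\ell+1)^d$ cells of the cubical block centred at the cell containing the $f$-image of its centre. Label it by the value of $\varphi$ at its centre, rounded to a multiple of $1/K$. Where these are undefined, make any choice. This source has size at most $K^d\le\exp(C\ell n^{-\theta})$.

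The measure $m$ has density at most $(2\varepsilon)^{-d\ell}$. It is carried by sequences with $|x_{i+1}-f(x_i)|_\infty\le\varepsilon$, and for large $n$ the cells of such a sequence form a path in the graph. A given path has $m$-mass at most $K^{-d}(2\ell^2)^{-d\ell}$. Its probability for the random walk is $K^{-d}(2\ell^2+2\ell+1)^{-d\ell}$. The ratio is at most $e^{2d}$.

Finally, the labels along the path are within $C\ell/K\le1$ of $y(\mathbf x)$ in the norm $\|\cdot\|_1$. Together with (3.1) this proves statement 2). $\square$

## 4. A system with no smooth model

**Proof of Theorem 4.1.** Put
$$b_n=\lceil2^nn^{-\gamma}\rceil,\qquad r_n=2b_n-b_{n+1},\qquad W_n=\mathbb Z/2^{b_n}\mathbb Z .$$
We consider $n\ge n_0$, where $n_0$ is large. Then
$$0<r_n\le2^{n+1}n^{-1-\gamma},\qquad r_n\le b_n/20,\qquad b_{n-1}\le0.6\,b_n .$$

**Step A.** *Words and partition functions.*

We shall choose inductively sets $S_n\subset W_n$ with $2^{b_n-r_n}$ elements. Once $S_n$ is chosen, we identify $W_{n+1}$, as a set, with
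$$\{(w',w'')\in W_n^2:\ w'+w''\in S_n\}.$$
If $w=(w',w'')$ is uniform in $W_{n+1}$, then $w'$ and $w''$ are each uniform in $W_n$, and $w'+w''$ is uniform in $S_n$.

Attach a word $[w]\in\{-1,1\}^{2^n}$ to each $w\in W_n$. For $n=n_0$ it is the constant word with letter $(-1)^w$. For larger $n$ it is the concatenation $[w'][w'']$.

Let $N\ge n_0$, put $\beta=N^{-\gamma}/20$, and let sets $B_k\subset W_k$, $k\ge N$, be given. Define weights by $\omega_N=1$ and
$$\omega_{k+1}(w)=\omega_k(w')\,\omega_k(w'')\,2^{-r_k\mathbf 1[w'+w''\in B_k]} .$$
For $n\ge N$ and $y\in[-1,1]^{2^n}$ put
$$Z_n(y)=2^{-b_n}\sum_{w\in W_n}\omega_n(w)\,e^{\beta\langle y,[w]\rangle}.$$

Now let $y=y'y''$ have length $2^{n+1}$. Choose $w',w''\in W_n$ independently, with probabilities proportional to the terms of $Z_n(y')$ and $Z_n(y'')$. Let $p_y$ be the law of $w'+w''$. It does not depend on $S_n$ or $B_n$. From the definitions,
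$$\frac{Z_{n+1}(y)}{Z_n(y')Z_n(y'')}=p_y(S_n\cap B_n)+\Phi(y)\le1+\Phi(y),\qquad\Phi(y):=2^{r_n}p_y(S_n\setminus B_n).\tag{4.1}$$
We have $\Phi\le2^{r_n}$, and $\Phi$ is tame because $2\beta\le1$.

**Step B.** *The set $S_n$ can be chosen with two properties:*

*a) the mean over $S_n$ of every nontrivial character of $W_n$ has modulus at most $2^{-b_n/4}$;*

*b) for all $N\le n$, all $B_N,\dots,B_{n-1}$ and every source of size at most $2^{b_n/10}$, there is $B_n$ with $|B_n|\le2^{0.9b_n}$ and $\mathbb E\,\Phi(\tilde y)\le2$.*

Cut $W_n$ into intervals of $2^{r_n}$ elements. Form $S_n$ by choosing one element from each interval, uniformly and independently. By Hoeffding's inequality, a) fails with probability at most $4\cdot2^{b_n}\exp(-2^{0.4b_n}/4)$.

Fix the data in b). Put $\bar p=\mathbb E\,p_{\tilde y}$ and $B_n=\{s:\bar p(s)>2^{-0.9b_n}\}$. Then $\bar p(S_n\setminus B_n)$ is a sum of independent variables in $[0,2^{-0.9b_n}]$, with mean at most $2^{-r_n}$. By Chernoff's bound it exceeds $2\cdot2^{-r_n}$ with probability at most $\exp(-2^{0.8b_n}/3)$.

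The number of possible data is at most
$$n\cdot2^{\sum_{k<n}|W_k|}\cdot\exp(2^{0.3b_n})\le\exp(2^{0.7b_n}).$$
So a) and b) hold simultaneously with positive probability. We fix such a set $S_n$.

Expanding in characters, a) gives for real functions $F,G$ on $W_n$ and uniform $w\in W_{n+1}$
$$|\operatorname{Cov}(F(w'),G(w''))|\le2^{-b_n/4}\sqrt{\operatorname{Var}F\operatorname{Var}G}.\tag{4.2}$$

**Step C.** *The system.*

Let $X$ consist of the sequences $(t;w_{n_0},w_{n_0+1},\dots)$, where $t=\sum t_i2^i$ is a $2$-adic integer and $w_n\in W_n$. We require that $w_n=w_{n+1}'$ if $t_n=0$, and $w_n=w_{n+1}''$ if $t_n=1$. Let $\nu$ be the measure under which $t$ has Haar distribution and each $w_n$ is uniform and independent of $t$.

The map $T$ replaces $t$ by $t+1$. It keeps $w_n$ whenever $t\not\equiv-1\pmod{2^n}$, and recomputes the finitely many other $w_n$. For $0\le i<2^n-1$ it maps the set $\{t\equiv i\bmod2^n,\ w_n=w\}$ onto $\{t\equiv i+1\bmod 2^n,\ w_n=w\}$. So $T$ preserves $\nu$, and it is aperiodic.

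Put $\xi=(-1)^{w_{n_0}}$. If $t\equiv0\pmod{2^n}$, the $\xi$-name of length $2^n$ is $[w_n]$.

The partitions $P_k=(t\bmod2^k,\ w_k)$ generate. For $n\ge k$, a $P_k$-name of length $2^n$ is determined by $t\bmod2^n$ and two elements of $W_n$. This proves statement 1).

To prove ergodicity, let $F$ be $P_k$-measurable. Let $F_n(w_n)$ be its average over the orbit segment on which $t\bmod2^n$ runs from $0$ to $2^n-1$. Then $F_{n+1}(w)=\frac12(F_n(w')+F_n(w''))$, so (4.2) gives $\operatorname{Var}F_{n+1}\le\frac34\operatorname{Var}F_n$. The functions $F$ and $F_n$ have the same conditional expectation on invariant sets. This conditional expectation is therefore constant, and $T$ is ergodic.

**Step D.** *We have $2^{-N}\log Z_N(y)\le C\beta^2$ for all $y$, where $C$ does not depend on $N$.*

For $n_0\le n\le N$ let $z_n\ge1$ be the maximum over $y$ of the mean of $e^{\beta\langle y,[w]\rangle}$, $w\in W_n$. Then $z_{n_0}\le\cosh(\beta2^{n_0})$, so $\log z_{n_0}\le C\beta^2$.

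The variance of $e^{\beta\langle y,[w]\rangle}$ is at most $\sinh^2(\beta2^n)\le\beta^24^ne^{b_n/10}$. By (4.2),
$$\log z_{n+1}\le2\log z_n+\beta^2\,4^ne^{b_n/10}2^{-b_n/4}.$$
The coefficients of $\beta^2$ are summable in $n$, which proves the claim.

**Step E.** *An upper bound along a smooth system.*

Let $\rho$ be a joining of $T$ with a smooth system. By density and symmetry, it suffices to prove $\int\xi\varphi\,d\rho\le0$ for Lipschitz $\varphi:M\to[-1,1]$.

Let $\rho_n$ be $\rho$ conditioned on $t\equiv0\pmod{2^n}$, and let $\mu_n$ be its projection to $M$. These measures satisfy (1.1). Apply Theorem 3.1 with some $\theta\in(\gamma,1)$, and put $\varepsilon_n=\mu_{n+1}(M\setminus G_{n+1})$.

For large $N$ and all $n\ge N$, the source for length $2^{n+1}$ has size at most $2^{b_n/10}$. Fix such an $N$. Choose $B_N,B_{N+1},\dots$ successively by property b), using these sources. Put
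$$Q_n=2^{-n}\int\log Z_n(y_n)\,d\mu_n .$$
By (1.1), (4.1), Jensen's inequality and Theorem 3.1,
$$\begin{aligned}2^{n+1}(Q_{n+1}-Q_n)&\le\int\log\big(1+\Phi(y_{n+1})\big)\,d\mu_{n+1}\\&\le\varepsilon_n(r_n+1)+\log(1+C2^{n+2}).\end{aligned}$$
Sum these inequalities and use Step D. For every $n\ge N$,
$$Q_n\le C\beta^2+CN^{-\gamma}\sum_{k\ge N}\frac{\varepsilon_k}{k}+CN2^{-N}.\tag{4.3}$$
By statement 1) of Theorem 3.1, the right side is $o(\beta)$ as $N\to\infty$.

**Step F.** *A lower bound.*

Keep in $Z_n$ only the term of the actual coordinate $w_n$, and integrate against $\rho_n$. The mean of $\langle y_n,[w_n]\rangle$ is $2^n\int\xi\varphi\,d\rho$.

The element $w_n$ is composed of $2^{n-k-1}$ elements of $W_{k+1}$. Each of them is penalized in $\omega_n$ with probability at most $|B_k|/|S_k|\le2^{-b_k/20}$. Hence
$$Q_n\ge\beta\int\xi\varphi\,d\rho-2^{-n}b_n-\sum_{k\ge N}2^{-k}r_k2^{-b_k/20}.$$
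The last sum is $o(\beta)$. Let $n\to\infty$, compare with (4.3), divide by $\beta$, and let $N\to\infty$. We obtain $\int\xi\varphi\,d\rho\le0$. $\square$

## 5. Permutations from small perturbations

Let $m$ be a large integer, let $k\le m$ be a power of $2$, and put $\eta=m^{-9}$. On $\mathbb T^2$, with coordinates $(b,c)$, let $S(b,c)=(b+1/k,c)$. The *cells* are the grid rectangles with sides $2^{-m}/k$ in $b$ and $2^{-m}$ in $c$.

**Proposition 5.1.** *Let $\sigma_u$, $u\in[0,1)$, be permutations of the cells which are constant in $u$ on each of $N\le2^m$ equal intervals. Then there is a composition $g_u$ of $L=O(m^7)$ area-preserving diffeomorphisms such that*
$$g_u(z)\in\sigma_u(\text{the cell of }z)$$
*for all $(u,z)$ outside a set of measure $O(m^{-2})$. Each factor is of one of two kinds.*

*1) A* large *factor is the time-one map of a divergence-free field. The field is independent of $u$, commutes with $S$, vanishes for $|c|\le\eta/4$, and has $C^r$ norm at most $C_rm^{C_r}$.*

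*2) A* small *factor is the identity for $|c|\le\eta/4$ and for $u$ near $0$ and $1$. As a function of $(u,z)$, it is $C_r2^{-m}$-close to the identity in $C^r$.*

*The constants $C_r$ depend only on $r$.*

**Proof.** We first work with piecewise affine maps, and smooth them at the end. Put $M=m^2$.

**Step A.** *Operations on digits.*

Write $i=\lfloor kb\rfloor\in\mathbb Z/k$. In binary notation, write $x=kb-i=0.s_0s_1\dots$ and $y=c=0.s_{-1}s_{-2}\dots$.

A *quarter turn* of a rectangle in the $(x,y)$-square is the rotation by $\pm\pi/2$ in the coordinates which make that rectangle a square. We perform it for all $i$ simultaneously.

The shift of digits is the baker map. It is a quarter turn of the whole square, followed by opposite quarter turns of the lower and upper halves. The exchange of two adjacent quadrants is a half turn of their union followed by a half turn of each. So the shift and all permutations of the four values of $(s_{-1},s_0)$ are bounded products of quarter turns.

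Consequently $O(M^3)$ quarter turns suffice for any permutation of the digits $s_j$, $|j|\le M$. They also suffice for adding one of these digits to another modulo $2$.

**Step B.** *Gates.*

Consider $q\le3m$ of these digits, all different from $s_{-M}$. A *gate* adds to one of them, modulo $2$, an arbitrary function $\phi\in\{0,1\}$ of $i$, the interval of $u$, and the other $q-1$ digits.

By Step A we may assume that the digits are $s_0,\dots,s_{q-1}$ and that the last is to be changed. Let $A$ be the *small shear* $y\mapsto y+2^{-M}\phi\bmod1$. Let $B$ add $s_{-M}$ to $s_{q-1}$.

The map $A$ adds $\phi$ to $s_{-M}$, and disturbs only digits of $y$. Neither map changes $\phi$. Thus $BA^{-1}BA$ restores $y$ and adds $(s_{-M}+\phi)+s_{-M}=\phi$ to $s_{q-1}$. It is the required gate.

**Step C.** *Permutations.*

A cell is a pair $(i,s)$ with $s=(s_{-m},\dots,s_{m-1})$. Let $e\in\mathbb Z/k$ be the number formed by the next $\log_2k$ digits of $x$. Put $\Lambda(i,s,e)=(i+e,s,e)$. This map is conjugate, by a permutation of digits, to the *slide* $b\mapsto b+\lfloor kc\rfloor/k$.

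Define
$$\sigma'(i,s,e)=(i,\ s',\ i'-i),\qquad\text{where }(i',s')=\sigma_u(i-e,s).$$
Then $\Lambda\sigma'\Lambda$ maps each cell onto its image under $\sigma_u$.

For fixed $u$ and $i$, the map $\sigma'$ permutes $\{0,1\}^q$, where $q=2m+\log_2k$. By Beneš's theorem [Be], every permutation of $\{0,1\}^q$ is a product of $2q-1$ gates changing the digits in the fixed order $1,2,\dots,q,\dots,2,1$. In total we use $O(m^7)$ quarter turns, slides and small shears.

**Step D.** *Smoothing.*

We replace each of these maps by a diffeomorphism equal to it outside a set of measure $O(\eta)$. All the maps preserve measure, so the errors add up to $O(m^7\eta)=O(m^{-2})$.

For a quarter turn of $[-1,1]^2$, put $\varrho=(x^{2p}+y^{2p})^{1/2p}$ with $p=1/\eta$. The set $\{\varrho\le t\}$ has area $\kappa t^2$, where $\kappa=4-O(\eta)$. All nonconstant orbits of the Hamiltonian $\pm\kappa\varrho^2/4$ have period $4$. By symmetry its time-one map is a quarter turn. Multiply the field by a function of $\varrho$ supported in $[\eta,1-\eta]$ and equal to $1$ on $[2\eta,1-2\eta]$. This gives a large factor, since our rectangles have sides at least $1/2$.

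For the slide, use a field $\lambda(c)\partial_b$. Here $\lambda$ is a smoothing of the step function which vanishes for $|c|\le\eta/4$. This is also a large factor.

For a small shear, consider each interval $J$ of $u$, each $i$, and each dyadic interval $I$ of $x$ of length $2^{1-q}$ on which $\phi=1$. There use the Hamiltonian
$$\pm2^{-M}(x-\min I)\,\chi_J(u)\,\chi_I(x)\,\chi_{[0,1]}(y).$$
Each cutoff vanishes within relative distance $\eta/4$ of the ends of its interval, and equals $1$ beyond relative distance $\eta$. With the right sign, the time-one map agrees with the shear outside a set of measure $O(\eta)$. The $C^r$ norm of the field is at most $C_r2^{-m^2+4m(r+2)}$, so this is a small factor. $\square$

## 6. Systems with a smooth model

**Proof of Theorem 6.1.** Put
$$h_0=4,\quad h_1=16,\quad h_{n+1}=2^{h_{n-1}^2},\qquad m_n=h_{n-1}^n,\qquad\eta_n=m_n^{-9}.$$
The ratios $\log h_{n+1}/\log h_n$ grow faster than exponentially. Hence
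$$m_n=h_n^{o(1)},\qquad e^{O(h_{n-1})}=h_{n+1}^{o(1)},\qquad2^{m_n}\ge h_{n+1}\quad(n\ge2).\tag{6.1}$$
In estimates of $C^r$ norms, $r$ is fixed, $n\to\infty$, and constants may depend on $r$. The construction starts at a large $n_0$. At stage $n$ we abbreviate
$$k=h_{n-1},\quad h=h_n,\quad h'=h_{n+1},\quad h''=h_{n+2},\quad m=m_n .$$

On $\mathbb T^3$ let
$$R_n(a,b,c)=(a+1/h,\ b+1/k,\ c).$$
The $j$-th *slab* is the set where $a=(j+u)/h$ with $0\le u<1$. The *$n$-cubes* are the half-open grid cubes of side $1/h'$. The map $R_n$ permutes them.

Steps A and B build a diffeomorphism from arbitrary permutations. Steps C–F choose the permutations so that it is isomorphic to $T$.

**Step A.** *One conjugation.*

Let $g_u$ come from Proposition 5.1, with the present $k$ and $m$. Let $g_u^l$ be the composition of its first $l$ factors, and let $Q^l$ be the composition of the large ones among them. Put $\Gamma_u^l=(Q^l)^{-1}g_u^l$. This map is the identity for $u$ near $0$ and $1$, and it changes with $l$ only at small factors.

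Put $\varepsilon=\eta_{n-1}/8$, and cut $[\varepsilon/2,\varepsilon]$ into $L$ equal intervals $I_l$. Their length is $h^{-o(1)}$. Define a path $Q_a$, even in $a\in[-\frac12,\frac12]$, as follows.

- It is the identity for $|a|\le\varepsilon/2$, and equals $Q^L$ for $|a|\ge\varepsilon$.
- If the $l$-th factor is large, $Q_a$ passes from $Q^{l-1}$ to $Q^l$ along the flow of that factor, during the middle third of $I_l$.
- If the $l$-th factor is small, $Q_a$ is constant on $I_l$.

For $|j|\le h/2$ let $l(j)$ be the number of midpoints of the $I_l$ below $|j|/h$. On the $j$-th slab put
$$G(a,z)=\big(a,\ Q_aS^j\,\Gamma_u^{l(j)}S^{-j}z\big),\qquad z=(b,c).$$
This is a volume-preserving diffeomorphism. It is the identity for $|c|\le\eta_n/4$ and for $|a|\le\varepsilon/2$. For $|a|\ge\varepsilon$ it acts on $z$ by $S^jg_uS^{-j}$.

The map $GR_nG^{-1}$ acts on $z$ either by $Q_{a+1/h}Q_a^{-1}S$, or by $S^{j+1}g^{\pm1}S^{-j}$ with $g$ a small factor. In the first case it differs from $R_n$ by flowing for time $1/h$ along a field of $C^r$ norm $h^{o(1)}$. In the second case it differs by $O(h^r2^{-m})$. In both cases it is $h^{-1+o(1)}$-close to $R_n$ in $C^r$.

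Let $\vartheta$ be a standard smooth step on $[0,1]$, equal to $0$ on $[0,1-2\eta_n]$ and to $1$ near $1$. Define a smooth function $v$ on the circle by
$$v=-\frac{j+\vartheta(u)}{h'}\quad(0\le j\le h-2),\qquad v=-\frac{(h-1)(1-\vartheta(u))}{h'}\quad(j=h-1).$$
Put
$$V(a,b,c)=(a,\ b,\ c+v(a)),\qquad A(a',b',c')=\big(b',\ c'+(h/k)\,b',\ a'\big).$$
Then $R'=AR_{n+1}A^{-1}$ is the translation by $(1/h,1/k,1/h')$. The map $VR'V^{-1}$ differs from $R_n$ by a shift of $c$ of $C^r$ size $h^{O(1)}/h'$. This shift is supported in $|a|\le3/h$, where $G$ is the identity.

Put $K_n=GVA$. It has the following properties.

(K1) $K_nR_{n+1}K_n^{-1}=U_nR_n$, where $U_n$ preserves $a$, is supported in $|a|\le\eta_{n-1}/8$, and is $h^{-1+o(1)}$-close to the identity in $C^r$.

(K2) On $|a'|\le\eta_n/8$ we have $K_n=VA$, and $\|(VA)^{\pm1}\|_{C^r}\le h^{O(1)}$.

(K3) $\|K_n^{\pm1}\|_{C^r}\le e^{O(h)}$.

For (K3), note that the sets $R'^j\{|a|<\varepsilon/2\}$, $0\le j<h$, cover the torus. On the $j$-th of them, $GV=(U_nR_n)^jVR'^{-j}$.

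For a point $(a',b',c')$ write
$$t'=\lfloor h'a'\rfloor,\qquad b'=\frac{j+u}{h}\ \ (0\le j<h),\qquad\bar b=c'+\frac uk,\qquad\bar c=a'-\frac j{h'},$$
with $a',\bar b,\bar c$ taken in $[0,1)$ modulo $1$. Under Lebesgue measure $(j,u,\bar b,\bar c)$ is uniform. If $|b'|\ge\varepsilon$ and $u\le1-2\eta_n$, then
$$K_n(a',b',c')=\big(b',\ S^jg_u(\bar b,\bar c)\big).\tag{6.2}$$

**Step B.** *Convergence.*

Put $E_{n_0}=\mathrm{id}$, $E_{n+1}=E_nK_n$ and $f_n=E_nR_nE_n^{-1}$. By (K3), $\|E_n^{\pm1}\|_{C^r}\le e^{O(h_{n-1})}$.

We have $f_{n+1}f_n^{-1}=E_nU_nE_n^{-1}$. By (K2) at stage $n-1$, on the support of $U_n$ the map $E_n$ agrees with a diffeomorphism which, together with its inverse, has $C^{r+1}$ norm at most
$$e^{O(h_{n-2})}h_{n-1}^{O(1)}=h_n^{o(1)}.$$
So $f_{n+1}f_n^{-1}$ is $h_n^{-1+o(1)}$-close to the identity in $C^r$. Hence the $f_n$ converge in $C^\infty$ to a volume-preserving diffeomorphism $f$.

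By (6.1), the diameters of the $E_n$-images of the $n$-cubes tend to zero.

**Step C.** *Partitions and markers.*

Some slow partition has a non-atomic law of names. Indeed, otherwise every slow partition generates a finite factor, and $X$ is an odometer $\varprojlim\mathbb Z/q_i$ with $q_i$ strictly increasing. Consider the parity of the number of $i$ with $x\equiv0\pmod{q_i}$. An interval of length $\ell\in[q_i,q_{i+1})$ contains at most one zero modulo $q_{i+1}$. So this partition has $O(\ell^2)$ names of length $\ell$, and is slow. It is not measurable with respect to a finite factor, a contradiction.

Joins of slow partitions are slow, and $\log_2h_{n+1}=h_{n-1}^2$. So, repeating terms if necessary, we can choose an increasing generating sequence of partitions $P_n$, $n\ge n_0$, with non-atomic laws of names and with
$$H_{P_n}(h_{n+1}^{11})\le h_{n-1}^{n-2}.$$

Let $\tau_n$ be given by Lemma 2.3 for $P_n$ and $w=h_{n+1}^{10}$. The *$n$-stretches* are the sets on which $\lfloor\tau_n/h_{n+1}^2\rfloor$ is constant. Each has measure at most $2h_{n+1}^{-8}$.

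Call $x$ an *$n$-slip* if $h_{n+1}^2$ divides $\tau_n(Tx)$. The slips have measure at most $2h_{n+1}^{-2}$. If $x$ is not a slip, then $\tau_n(Tx)=\tau_n(x)+1$, and $x$ and $Tx$ lie in the same stretch.

**Step D.** *The inductive statement.*

We construct maps $\lambda_n$ from $X$ to the set of $n$-cubes, together with the maps $K_n$. The *first side* of a cube is its projection to the $a$-axis. We require the following.

(L1) The law of $\lambda_n$ is within $2/h$ of uniform. The law of its first side is within $1/h'$ of uniform.

(L2) If $x$ is not an $n$-slip, then $\lambda_n(Tx)$ and $R_n\lambda_n(x)$ have the same first side. They are equal unless $\lambda_n(x)$ lies in the slab $j=h-1$.

(L3) $\lambda_n(x)$ is determined by the values of $P_n,\tau_{n_0},\dots,\tau_n$ at the points $T^ix$, $|i|\le2h$.

(L4) Outside a set of measure $O(1/h_{n-2})$, the map $K_n$ takes the closure of $\lambda_{n+1}(x)$ into $\lambda_n(x)$, and $P_n(x)$ is a fixed function of $\lambda_{n+1}(x)$.

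To obtain $\lambda_{n_0}$, apply Lemma 2.4 to the $n_0$-stretches and to the cube containing $R_{n_0}^{\tau_{n_0}(x)}(\omega)$, where $\omega$ is uniform in $\mathbb T^3$. Then (L1)–(L3) hold at $n_0$.

**Step E.** *The inductive step.*

Let $N(x)$ be the $(\lambda_n,P_n)$-name of $x$ of length $h'$. By (L3) and Lemma 2.3, its entropy is at most
$$(n+1)\big(h_{n-1}^{n-2}+\log_2(2h'^{10})\big)\le m/k .$$
By Markov's inequality, the names of probability less than $2^{-m/2}$ have total probability at most $2/k$.

*Coding of names.* Fix a grid interval of length $1/h'$, and consider the names whose initial cube has this first side. Cut $[0,1)$ into intervals $I_N$ whose lengths are the conditional probabilities of these names. For $a$ in the grid interval and $\bar b\in I_N$, put $\mathcal N(a,\bar b)=N$.

*A randomized label.* For $x\in X$ and uniform $\omega\in[0,1)^3$, define a point $Z=(a',b',c')\in\mathbb T^3$ as follows.

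- Put $a'=\omega_1+\tau_{n+1}(x)/h'\bmod1$, $t'=\lfloor h'a'\rfloor$ and $x_0=T^{-t'}x$.
- Let $a_0$ be the point at relative position $\omega_2$ in the first side of $\lambda_n(x_0)$. Put $b'=a_0+t'/h$.
- Choose $c'$ so that $\bar b$ is at relative position $\omega_3$ in $I_{N(x_0)}$.

The variable $a'$ is uniform and independent of $x$. So $x_0$ has law $\nu$ and is independent of $a'$. Given $a'$ and $b'$, the variable $\bar b$ is uniform. By (L1), the law of $Z$ is within $1/h'$ of Lebesgue measure.

Call an event *negligible* if its probability is $O(1/h_{n-2})$. Outside a negligible event the following hold:

i) none of $x_0,\dots,T^{h'-1}x_0$ is an $n$-slip, and $t'\ge j$;

ii) $|b'|\ge\varepsilon$ and $u\le1-2\eta_n$;

iii) $\bar b$ is farther than $2^{-m}$ from the ends of $I_{N(x_0)}$.

For iii) we use that $|I_{N(x_0)}|\ge2^{-m/2}$ with probability at least $1-2/k$.

*Choice of permutations.* For any $(u,\bar b,\bar c)$ put $t=\lfloor h'\bar c\rfloor$. Let $Y(u,\bar b,\bar c)$ be the $(b,c)$-projection of the cube at time $t$ in the name $\mathcal N((u-t)/h,\bar b)$. This is a square of side $1/h'$, hence a union of cells. It depends on $u$ only through the grid interval $J\ni u$ of length $h/h'$.

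Under i) we have $t=t'-j$ and $a_0=(u-t)/h$. By (L2), the cube $\lambda_n(T^tx_0)$ lies in slab $0$, and $\lambda_n(x)=R_n^j\lambda_n(T^tx_0)$. Therefore
$$\lambda_n(x)=(\text{the grid interval containing }b')\times S^jY(u,\bar b,\bar c).\tag{6.3}$$

Let $Y'$ be the value of $Y$ at the centre of the cell of $(\bar b,\bar c)$. Under i) and iii), $Y'=Y$. By (6.3) and (L1), the law of $(J,Y')$ is within $O(1/h_{n-2})$ of uniform. The same is then true when $(u,\bar b,\bar c)$ is distributed by Lebesgue measure.

Hence for each $J$ there is a permutation of the cells which sends each cell into its square $Y'$, with a negligible proportion of exceptions on average over $J$. Apply Proposition 5.1 to these permutations, and define $K_n$ by Step A. By (6.2) and (6.3), $K_n(Z)\in\lambda_n(x)$ outside a negligible event.

*Passing to cubes.* Outside another negligible event, $K_n(Z)$ is farther than $1/(hh')$ from the faces of the $n$-cubes. By (K3), the image of an $(n+1)$-cube has diameter at most $e^{O(h)}/h''<1/(hh')$. So $K_n$ takes the closed $(n+1)$-cube of $Z$ into $\lambda_n(x)$.

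Moreover, $P_n(x)$ is the $P_n$-entry at time $t'$ of the name $\mathcal N(b'-t'/h,\bar b)$. On an $(n+1)$-cube, $t'$ and the grid interval of $b'-t'/h$ are constant, and $\bar b$ varies by less than $2^{-m}$. So under iii), $P_n(x)$ can be read at the centre of the cube of $Z$.

*Removing the randomness.* Apply Lemma 2.4 to the $(n+1)$-stretches and to the following pair: the $(n+1)$-cube of $Z$, and the indicator of the event that both conclusions just obtained hold. This pair has at most $2h''^3$ values, so the error in the lemma is at most $1/h''$.

Let $\lambda_{n+1}(x)$ be the cube of $Z(x,\omega_i)$ on the $i$-th stretch. Then (L4) holds at $n$, and (L1) and (L3) hold at $n+1$.

If $x$ is not an $(n+1)$-slip, then $x$ and $Tx$ use the same $\omega_i$, and $a'$ increases by $1/h'$. If also $t'\ne h'-1$, then $x_0$ and $\bar b$ are unchanged, so $Z(Tx)=R_{n+1}Z(x)$. This is (L2) at $n+1$.

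**Step F.** *The isomorphism.*

By (L4) and the Borel–Cantelli lemma, for almost every $x$ the closures of the sets $E_n(\lambda_n(x))$ are eventually nested. They shrink to a point $\Psi(x)$, and $\Psi(x)\in E_n(\lambda_n(x))$ for all large $n$.

By (L1), $\Psi$ sends $\nu$ to Lebesgue measure. By (L1) and (L2), $\lambda_n\circ T=R_n\lambda_n$ with probability tending to $1$. Since $f_n\to f$, this gives $\Psi T=f\Psi$ almost everywhere.

Finally, $\Psi(x)$ determines $\lambda_n(x)$ for all large $n$. By (L4) it therefore determines $P_n(x)$ for all large $n$. These partitions increase and generate, so $\Psi$ is an isomorphism. $\square$

**Proof of Corollary 6.2.** A partition is slow if, for every large $\ell$, it has at most $\ell^C$ names of length $\ell$ outside a set of measure $1/\ell$.

For subshifts of polynomial complexity this holds by assumption. For interval exchanges, partitions into intervals have $O(\ell)$ names. For discrete spectrum, the same is true of the partitions obtained by applying an eigenfunction and cutting the circle into arcs.

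For a horocycle map, use partitions into finitely many relatively compact sets with piecewise smooth boundary, together with the complement of their union. Discard the points high in the cusps, and those whose first $\ell$ iterates come within $\ell^{-3}$ of a boundary. This can be done with a loss of measure at most $1/\ell$. The remaining set is covered by polynomially many balls of radius $\ell^{-6}$. Nearby orbits separate at most quadratically, so the remaining points in one ball have the same name. $\square$
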